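\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,stmaryrd,hyperref}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\EE{\mathbb E}\def\QQ{\mathbb Q}
\def\RR{\mathbb R}\def\WW{\mathbb W}\def\ZZ{\mathbb Z}
\def\bfI{\mathbf I}\def\bfJ{\mathbf J}\def\bfR{\mathbf R}\def\bfP{\mathbf P}
\def\bfS{\mathbf S}\def\bfF{\mathbf F}\def\bfw{\mathbf w}
\def\bdf{\boldsymbol f}\def\bdg{\boldsymbol g}
\def\frkp{\mathfrak p}\def\frkl{\mathfrak l}\def\frkb{\mathfrak b}\def\frkz{\mathfrak z}
\def\frkX{\mathfrak X}\def\frkY{\mathfrak Y}\def\frkU{\mathfrak U}
\def\calo{\mathcal O}\def\cale{\mathcal E}\def\calr{\mathcal R}\def\cals{\mathcal S}
\def\scra{\mathscr A}\def\scrb{\mathscr B}\def\scri{\mathscr I}
\def\scrl{\mathscr L}\def\scrp{\mathscr P}
\def\U{\mathrm U}\def\GL{\mathrm{GL}}\def\Hom{\mathrm{Hom}}\def\Ind{\mathrm{Ind}}
\def\Inj{\mathrm{Inj}}\def\Sur{\mathrm{Sur}}\def\ord{\mathrm{ord}}
\def\sm{\mathrm{sm}}\def\alg{\mathrm{alg}}\def\d{\mathrm d}
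\def\half{\tfrac12}\def\hot{\widehat\otimes}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\renewcommand{\thepart}{\Roman{part}}
\begin{document}
\title{$p$-adic $L$-functions for $\U(n+1)\times\U(n)$ in every range of weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct the square-root $p$-adic $L$-function of a pair of Hida families on $\U(n+1)\times\U(n)$ for each of the $\binom{2n+1}{n}$ ways in which the two weights can interlace. Iterated theta lifts carry the Gan-Gross-Prasad period, whatever its signature, to a period of non-tempered forms on definite unitary groups. No non-vanishing hypothesis is needed. The interpolation formula has the Gamma factors and the modified Euler factor predicted by Coates and Perrin-Riou, and one period for each family. It holds at generic classical points whose weights satisfy a mild spacing condition. We deduce the existence of bounded anticyclotomic $p$-adic $L$-functions in every range.
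\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{HHY} Harris, Hsieh and Yamana attached a five-variable $p$-adic $L$-function to a pair of Hida families on $\U(2,1)\times\U(1,1)$. Its square interpolates central Rankin-Selberg $L$-values in the shifted piano range of weights, while the function constructed earlier in \cite{HY} does so in the piano range. For $\U(n+1)\times\U(n)$ there are $\binom{2n+1}{n}$ such ranges, and the conjectures of \cite{CPR,Gre} predict one $p$-adic $L$-function for each of them. In most ranges the relevant period is not a cup product on a Shimura variety, and Harris records in the introduction of \cite{Har} that no construction is then in sight. The aim of this paper is to give a construction which works in every range and for every $n\geq2$.

Let $E\subset\CC$ be an imaginary quadratic field and $p$ an odd prime which splits in $E$. We identify $\CC$ with $\overline\QQ_p$ by a fixed isomorphism, which singles out a prime $\frkp$ of $E$. Let $\AA$ and $\EE$ be the ad\`ele rings of $\QQ$ and $E$, and $\calo$ the integer ring of a finite extension of $\QQ_p$, which we enlarge freely.

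\subsection{Ordinary families}

Let $\Pi$ be a conjugate self-dual cuspidal automorphic representation of $\GL_r(\EE)$. It has \emph{weight} $\lambda=(\lambda_1>\dots>\lambda_r)$, where $\lambda_i\in\frac{r-1}2+\ZZ$, if $\Pi_\infty$ is induced from the characters $(z/\bar z)^{\lambda_i}$. We call it \emph{ordinary} if in addition $\Pi_\frkp$ is induced from unitary characters $\alpha_1,\dots,\alpha_r$ of $\QQ_p^\times$ with $\ord_p\alpha_i(p)=-\lambda_i$.

Let $\bfI$ be a flat complete noetherian local $\calo$-algebra with finite residue field such that $\bfI_\CC=\bfI\otimes_\calo\overline\QQ_p$ is a domain. Let $\frkX$ be a set of $\overline\QQ_p$-points of $\bfI$.

\begin{definition}\label{def:11}
An \emph{ordinary family} $\bdf$ of rank $r$ over $\bfI$ assigns to each $Q\in\frkX$ an ordinary representation $\Pi_Q$ of $\GL_r(\EE)$ so that the following hold.
\begin{enumerate}
\item The Galois representations of the $\Pi_Q$ are the fibres of a continuous representation on a finite $\bfI$-module, ramified at finitely many places.
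\item The characters $a\mapsto\alpha_{Q,i}(a)|a|^{(1-r)/2}a^{\lambda_{Q,i}+(1-r)/2}$ are the specializations of continuous characters $\QQ_p^\times\to\bfI^\times$.
\item For each weight that occurs, the points of that weight are Zariski dense.
\end{enumerate}
We call $\bdf$ a \emph{Hida family} if every weight occurs.
\end{definition}

A component of the ordinary Hecke algebra of a unitary group whose Galois representation is generically absolutely irreducible is a Hida family in this sense, once a proper closed set of points is discarded. The families of \cite{HY,HHY} are examples.

\subsection{The ranges of weights}

Let $\Pi$ and $\Sigma$ be ordinary representations of ranks $n+1$ and $n$, with weights $\lambda$, $\mu$ and characters $\alpha_i$, $\beta_j$. We write $L(s,\Pi\times\Sigma^\vee)$ for the \emph{complete} $L$-function, whose archimedean factor is $\prod_{i,j}\Gamma_\CC(s+|\lambda_i-\mu_j|)$.

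List the $2n+1$ numbers $\lambda_i,\mu_j$ in decreasing order. The resulting word $\bfw$ in the letters $\lambda$ and $\mu$ is the \emph{type} of $(\lambda,\mu)$. For $n=2$ the piano range has type $\lambda\mu\lambda\mu\lambda$ and the shifted piano range has type $\lambda\mu\lambda\lambda\mu$. We say that $(\lambda,\mu)$ is \emph{spaced} if no two neighbours in this list differ by exactly $1$. This restricts only neighbours that carry the same letter.

\subsection{The modified Euler factor}

The factor of Coates and Perrin-Riou is given by
\[\frac1{\cale_p(\Pi,\Sigma)}=L\bigl(\half,\Pi_p\times\Sigma_p^\vee\bigr)\prod_{\lambda_i>\mu_j}\gamma\bigl(\half,\alpha_i\beta_j^{-1}\bigr)\prod_{\lambda_i<\mu_j}\gamma\bigl(\half,\alpha_i^{-1}\beta_j\bigr).\]
Here the $L$-factor is the product over both primes above $p$, and the gamma factors are taken with respect to the standard additive character. Since all the characters are unitary, $\cale_p(\Pi,\Sigma)$ is finite and non-zero.

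\subsection{Many-variable $p$-adic $L$-functions}

Let $\bdf=\{\Pi_Q\}_{Q\in\frkX}$ and $\bdg=\{\Sigma_{Q'}\}_{Q'\in\frkX'}$ be Hida families of ranks $n+1$ and $n\geq2$ over $\bfI$ and $\bfI'$. Their tame ramification is arbitrary. We replace $\bfI$ and $\bfI'$ by the finite extensions specified in \S\ref{ssec:32}.

\begin{theorem}\label{thm:11}
For every type $\bfw$ there are an element $\scrl^\bfw_{\bdf,\bdg}\in\bfI\hot_\calo\bfI'$, non-empty Zariski open subsets $\frkU\subset\frkX$ and $\frkU'\subset\frkX'$, and non-zero numbers $\Omega_Q$ $(Q\in\frkU)$ and $\Omega'_{Q'}$ $(Q'\in\frkU')$ such that
\[\scrl^\bfw_{\bdf,\bdg}(Q,Q')^2=\cale_p(\Pi_Q,\Sigma_{Q'})\frac{L\bigl(\frac12,\Pi_Q\times\Sigma_{Q'}^\vee\bigr)}{\Omega_Q\,\Omega'_{Q'}}\]
for all $(Q,Q')\in\frkU\times\frkU'$ whose weights are spaced and of type $\bfw$. This property, even for a single pair of weights, determines $\scrl^\bfw_{\bdf,\bdg}$ up to multiplication by $\mathrm{Frac}(\bfI_\CC)^\times\mathrm{Frac}(\bfI'_\CC)^\times$.
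\end{theorem}

\begin{remark}
\begin{enumerate}
\item The essential point is that each period depends on one family's point only. This is the expected shape, since the Deligne period of a tensor product factors in this way within each range (cf.\ \cite{GHL}). The CM periods and the power of $\sqrt{-1}$ in \cite{HHY} are absorbed in $\Omega_Q\Omega'_{Q'}$. The cross ratios of $\scrl^\bfw_{\bdf,\bdg}$ are canonical, and so is its divisor apart from components pulled back from $\bfI$ or $\bfI'$.
\item For $n=2$ the theorem covers all ten ranges, two of which are those of \cite{HY,HHY}. For general $n$ the piano range has been studied in \cite{Liu,LS,Dim}, and \cite{Har} gives a one-variable measure when both forms are holomorphic.
\item We do not identify $\Omega_Q$ and $\Omega'_{Q'}$ with motivic periods or Petersson norms, and in this respect \cite{HY,HHY} are more precise in their ranges. Nor do we prove the formula outside $\frkU\times\frkU'$ or at weights that are not spaced. Of course $\scrl^\bfw_{\bdf,\bdg}=0$ in a range where the root number is $-1$.
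\item Like the Ichino-Ikeda formula itself, the proof relies on the endoscopic classification \cite{Mok,KMSW}. We use it for generic parameters only.
\end{enumerate}
\end{remark}

\subsection{One-variable $p$-adic $L$-functions}

Let $\Gamma$ be the Galois group of the anticyclotomic $\ZZ_p$-extension of $E$, and $\WW$ the completion of the maximal unramified extension of $\calo$. For a fixed pair of representations no point has to be excluded, and a single period suffices.

\begin{theorem}\label{thm:12}
Let $\Pi$ and $\Sigma$ be ordinary representations of ranks $n+1$ and $n\geq2$ whose weights are spaced and of any type. There are $\scrl_{\Pi,\Sigma}\in\WW\ps\Gamma$ and $\Omega\in\CC_p^\times$ such that
\[\scrl_{\Pi,\Sigma}(\chi)^2=\cale_p(\Pi\otimes\chi,\Sigma)\frac{L\bigl(\frac12,(\Pi\otimes\chi)\times\Sigma^\vee\bigr)}{\Omega}\]
for every finite order character $\chi$ of $\Gamma$. In particular, if one of these central values is non-zero, then all but finitely many of them are non-zero.
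\end{theorem}

For $n=1$ and type $\lambda\lambda\mu$ the analogous function is that of \cite{BDP}.

\subsection{Outline of the construction}

A repetition $\lambda\lambda$ in $\bfw$ is removed by inserting $\mu\lambda\mu$, and a repetition $\mu\mu$, or a $\mu$ at either end, by inserting $\lambda\mu\lambda$. For example, the type $\mu\lambda\lambda\lambda\mu$, whose period pairs a generic form on $\U(2,1)$ with a form on the compact group $\U(2)$, becomes
\[(\lambda\mu\lambda)\,\mu\,\lambda\,(\mu\lambda\mu)\,\lambda\,(\mu\lambda\mu)\,\lambda\,\mu\,(\lambda\mu\lambda),\]
the piano type for $\U(9)\times\U(8)$. Each insertion is realized by two theta lifts, which add a Hecke character $\chi$ to one parameter and $\chi|\cdot|^{1/2}\boxplus\chi|\cdot|^{-1/2}$ to the other. A see-saw identity shows that the period does not change. At the end the groups are definite, and the period is a finite sum that can be interpolated.

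Adding Hecke characters to change the interlacing is a familiar device in work on Deligne's conjecture \cite{GHL}. In its usual form it requires central twists $L(\frac12,\Pi\otimes\chi)$ to be non-zero. Our lifts involve $\Pi$ and $\Sigma$ only through $L$-values at $1$ and $\frac32$, which never vanish. The resulting parameters are relevant in the sense of \cite{GGP}.

The other ingredients are the following:
\begin{itemize}
\item the see-saws relating Bessel and Fourier-Jacobi periods, used by Gan and Ichino \cite{GI} and by Xue \cite{Xue}, whose comparison of local integrals we adapt at the real place;
\item the formula of Li, Liu, Su and Sun \cite{LLSS} for integrals over the open orbit;
\item interpolation by means of the open orbit, as in \cite{Loe,LS}, which we carry out with Emerton's ordinary parts \cite{Eme}.
\end{itemize}
We discard throughout all factors that depend on one family only, much as cross ratios are used in \cite{Chen}. Thus no auxiliary $p$-adic $L$-function of $\Pi$ or $\Sigma$ is needed, and the theta lifts themselves are never interpolated.

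\section*{Notation}

Let $\epsilon$ be the quadratic character of $E/\QQ$. A Hecke character $\chi$ of $E$ has \emph{weight} $c\in\frac12\ZZ$ if $\chi|_{\AA^\times}=\epsilon^{2c}$ and $\chi_\infty(z)=(z/\bar z)^c$. Then $\ord_p\chi_\frkp(p)=-c$. Fix a character $\kappa$ of weight $\frac12$. Put $\chi[1]=\chi$ and $\chi[2]=\chi|\cdot|^{1/2}\boxplus\chi|\cdot|^{-1/2}$. A character of $\Gamma$ is \emph{arithmetic} if it is the $p$-adic avatar of a Hecke character of integral weight. Such Hecke characters exist in every integral weight, are unramified outside $p$, and are trivial at the non-split primes.

The \emph{parameter} of an automorphic representation of a unitary group is its weak base change. We realize the contragredient of a cuspidal representation as its complex conjugate, and write $[G]=G(\QQ)\backslash G(\AA)$. At a split prime $l$ we choose $\frkl|l$ and identify unitary groups with general linear groups. The \emph{line} of a supercuspidal representation $\rho$ of a general linear group is $\{\rho|\det|^a\mid a\in\RR\}$. We denote normalized induction to a unitary group by $\tau\rtimes\pi^0$, and the conjugate dual of $\tau$ by $\tau^*$.

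We regard elements of completed tensor products of rings like $\bfI$ as functions of their $\overline\QQ_p$-points. Arguing one variable at a time, we see that such a function is zero if it vanishes on a product of Zariski dense sets, and that a product of non-zero functions is non-zero.

\part{Automorphic Theory}

\section{Theta lifts}

\subsection{The Weil representation}

Every Hermitian or skew Hermitian space comes with an orthogonal basis, and $g\mapsto\bar g$ is the entrywise conjugation on its unitary group. It takes each irreducible local representation $\pi$ to $\pi^\vee$ \cite{MVW}. Hence a unitary $\pi$ carries an antiunitary operator $J$, unique up to a scalar, with $J\pi(g)=\pi(\bar g)J$.

Let $V$ be Hermitian and $W$ skew Hermitian. Hecke characters $\nu_V,\nu_W$ with $\nu_V|_{\AA^\times}=\epsilon^{\dim W}$ and $\nu_W|_{\AA^\times}=\epsilon^{\dim V}$ split the metaplectic cover over $\U(V)$ and $\U(W)$ respectively. Let $\omega=\omega_{V,W}$ be the Weil representation of \cite{GI}, composed with $g\mapsto\bar g$ on $\U(W)$. Irreducible local representations $\pi$ of $\U(V)$ and $\pi^\circ$ of $\U(W)$ are \emph{lifts} of each other if $\pi\boxtimes\pi^{\circ\vee}$ is a quotient of $\omega$. By Howe duality \cite{Howe,Min,GT} each determines the other, and the quotient map is unique up to a scalar. It induces surjections
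\[\omega\otimes\pi^\circ\to\pi,\qquad\omega\otimes\pi^\vee\to\pi^{\circ\vee},\]
which we call \emph{theta maps}. The global theta maps are given by integration against theta functions.

\subsection{Local lifts}

Let $X$ be one of the spaces $V,W$ and $Y$ the other. Put $e=\dim Y-\dim X$, and let $\theta(\pi)$ be the lift to $\U(Y)$ of a representation $\pi$ of $\U(X)$. We use the following known facts.

\smallskip
(T1) Let $e\in\{1,2\}$. If all the data are unramified at an odd prime, then a spherical $\pi$ has a spherical lift, and the quotient map is non-zero on the spherical vector of $\omega$. The parameter $\Phi\otimes\nu_X$ is sent to $(\Phi\boxplus1[e])\otimes\nu_Y$ (\cite[Chapter 5]{MVW}, \cite{Kud,Min}).

\smallskip
(T2) At a non-split prime, the dimensions of first occurrence of $\pi$ in the two Witt towers of a given parity add up to $2\dim X+2$ \cite{SZ}. So when $e=1$, the lift is non-zero for at least one of the two spaces $Y$. It is non-zero for both if the prime is inert, $\pi$ is spherical and $\nu_X$ is ramified, because Kudla's theorem on cuspidal supports \cite{Kud} then excludes lifts to dimension less than $\dim X$.

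\smallskip
(T3) At a split prime $\omega$ is, up to twists by $\nu_X$ and $\nu_Y$, the space $\cals(\Hom(V,W))$. Let $m$ be the number of members of the cuspidal support of $\pi$ on the line of $\nu_X$. The filtration by rank shows that $\theta(\pi)=0$ if $e<-m$. If $m=0$, $e>0$ and $\pi$ is unitary, then $\theta(\pi)$ is the irreducible representation induced from $\pi\nu_X^{-1}\nu_Y$ and the character $\nu_Y\circ\det$ of $\GL_e$, and the quotient map is non-zero on the functions supported on maps of maximal rank \cite{Min}.

\smallskip
(T4) A discrete series of $\U(r,s)$ is given by a Harish-Chandra parameter in which $r$ entries are marked $+$ and $s$ entries are marked $-$. Let $e\in\{1,2\}$, and subtract the weights of $\nu_X$ and $\nu_Y$ from the parameters. Suppose that all entries of $\pi$ have absolute value at least $\frac{e+1}2$. Keep the signs of the positive entries, reverse those of the negative entries, and insert $0$ (if $e=1$) or $\frac12,-\frac12$ (if $e=2$) with any one sign. The resulting discrete series is the lift of $\pi$ to the group of the resulting signature (\cite{Li}, cf.\ \cite[\S4]{Ich}). The pair occurs as a closed subspace of the Hilbert space of $\omega$ \cite[Proposition 1.2]{Ich}. For $e=0$ the same rule, with no insertion, gives the only signature with a non-zero lift \cite{Paul}. Hence if $e=2$, then $\pi$ has no lift to the preceding space in the Witt tower of $Y$.

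\subsection{Global lifts}

\begin{proposition}\label{prop:21}
Let $\dim X\geq2$ and $e\in\{1,2\}$. Let $\pi$ be an irreducible cuspidal representation of $\U(X)(\AA)$ of multiplicity one. Assume that $\pi_\infty$ and $Y_\infty$ are as in {\rm(T4)}, and that the cuspidal support of $\pi_p$ avoids the line of $\nu_X$.
\begin{enumerate}
\item If all the local lifts are non-zero and the partial $L$-value $L^S\bigl(\frac{1+e}2,\pi\otimes\nu_X^{-1}\bigr)$ is finite and non-zero, then $\theta(\pi)\neq0$.
\item If $\theta(\pi)\neq0$, then it is irreducible, cuspidal, of multiplicity one, and its lift to $\U(X)$ is $\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
The lifts to the smaller spaces in the tower of $Y$ vanish by (T3) and (T4). Thus $\theta(\pi)$ is cuspidal, and by Howe duality it is irreducible or zero. The Rallis inner product formula \cite[Theorem 1.2]{GQT} writes its Petersson pairing as the complete $L$-value at $\frac{1+e}2$ times normalized local zeta integrals. These integrals are non-zero when the local lifts are, by \cite[\S11]{GQT} at the finite places and \cite[Proposition 1.2]{Ich} at the real place. Since local $L$-factors have no zeros, (1) follows.

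Let $\pi'$ be any cuspidal realization of $\theta(\pi)$. The cuspidal support of $\pi'_p$ has exactly $e$ members on the line of $\nu_Y$, so $\pi'$ has no lift to a space smaller than $X$. Its lift to $\U(X)$ is therefore cuspidal, and the Rallis inner product formula in the first term range \cite{Yam} expresses the norm of that lift through the matrix coefficients of $\pi'$. The lift is non-zero for $\pi'=\theta(\pi)$ by adjointness, and hence for every $\pi'$. Being isomorphic to $\pi$, it equals $\pi$. Thus no $\pi'$ is orthogonal to $\theta(\pi)$, which proves multiplicity one.
\end{proof}

\subsection{The see-saw identity}\label{ssec:24}

Let $V=V'\oplus E$, where $E$ has the norm form. Choose the splittings so that $\omega_{V,W}=\omega_{V',W}\otimes\omega_{E,W}$ on $\U(V')\times\U(W)$, where $\omega_{E,W}$ is split by $\kappa$. Let $\pi,\sigma$ be cuspidal representations of $\U(V),\U(V')$, and $\pi^\circ,\sigma^\circ$ cuspidal representations of $\U(W)$. Put
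\[\scra=\pi\otimes\sigma^\vee,\qquad\scrb=\pi^\circ\otimes\omega_{V,W}\otimes\sigma^\vee,\qquad\scra^\circ=\pi^\circ\otimes\sigma^{\circ\vee}\otimes\omega_{E,W}.\]
Integration over $[\U(V')]$ defines a period on $\scra$, and integration over $[\U(W)]$ defines one on $\scra^\circ$. On $\scrb$ we have the absolutely convergent integral
\begin{equation}\label{tag:21}
\int_{[\U(W)]}\int_{[\U(V')]}F(g)\,\theta_\phi(h,g)\,f'(h)\,\d h\,\d g.
\end{equation}
If $\pi,\pi^\circ$ are lifts of each other, and likewise $\sigma,\sigma^\circ$, then the theta maps give surjections $\scra\leftarrow\scrb\rightarrow\scra^\circ$, and both periods pull back to \eqref{tag:21}.

We have the same surjections at each place $v$. Vectors of $\scra_v$ and $\scra_v^\circ$ are \emph{linked} if they are the images of one element of $\scrb_v$.

\section{Passage to the piano position}

Fix a type $\bfw$. Until \S\ref{ssec:62}, $\bdf$ and $\bdg$ may be any ordinary families of ranks $n+1$ and $n$ in which a spaced pair of weights of type $\bfw$ occurs.

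\subsection{Auxiliary characters}

Let $d$ be the number of occurrences of $\lambda\lambda$ in $\bfw$. Counting runs of equal letters shows that $\mu\mu$ occurs $d$ times in the word $\mu\bfw\mu$. We give the two outer letters of this word the values $\pm\infty$. Number the occurrences of $\lambda\lambda$ by $1,3,\dots,2d-1$ and those of $\mu\mu$ by $2,4,\dots,2d$.

Let $c=(c_1,\dots,c_{2d})$ with $c_k\in\frac{n+k-1}2+\ZZ$. We call $(\lambda,\mu,c)$ \emph{admissible} if $(\lambda,\mu)$ has type $\bfw$ and each $c_k$ lies strictly between the two entries of the $k$th occurrence. Such a $c$ exists exactly when $(\lambda,\mu)$ is spaced. The order of the $c_k$ depends only on $\bfw$.

\begin{lemma}\label{lem:31}
There are Hecke characters $\chi_1,\dots,\chi_{2d}$ of admissible weights and distinct odd inert primes $q_1,\dots,q_{2d}$ such that
\begin{enumerate}
\item $\chi_j\chi_k^{-1}$ has root number $+1$ whenever $j-k$ is odd;
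\item $\chi_k$ ramifies at $q_k$, while $\bdf$, $\bdg$, $\kappa$ and the other $\chi_j$ do not.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with any characters of admissible weights. The compact group $\prod_v\U(1)(\QQ_v)$, with $v$ running over the non-split places, embeds in $[\U(1)]$. So we may twist each $\chi_k$ by a character of weight $0$ with prescribed components at all non-split primes. Compute root numbers with an additive character trivial on $\AA$. Split primes contribute $1$. At an odd inert prime a character extending $\epsilon$, with conductor exponent $a$, contributes $(-1)^a$ times a fixed sign, by the theorem of Fr\"ohlich and Queyrut and the formula for unramified twists.

For each pair violating (1) take a new inert prime $q$, and twist $\chi_j$ and $\chi_k$ there by two characters of conductor $q^2$ whose ratio has conductor $q$. This changes the root number of that pair only. Finally twist $\chi_k$ at a new prime $q_k$ by a character of conductor $q_k^2$, which changes no root number.
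\end{proof}

We let $\chi_k$ vary. For a tuple $t=(t_1,\dots,t_{2d})$ of arithmetic characters of $\Gamma$ we replace $\chi_k$ by $\chi_kt_k$ without changing the notation, and call the resulting tuple $c$ of weights the weight of $t$. We say that $t$ is \emph{good} if $L(\frac12,\chi_j\chi_k^{-1})\neq0$ whenever $j-k$ is odd.

For admissible weights these values are interpolated by the anticyclotomic Katz $p$-adic $L$-function of $\chi_j\chi_k^{-1}$ or of its conjugate. That function is non-zero, since its $\mu$-invariant is finite when the root number is $+1$ \cite[Theorem A]{Hsi}. Hence the $t$ of admissible weight that are not good lie in a proper closed subset. Put
\[\bfJ=\bfI\ps{\Gamma^{2d}},\qquad\bfJ'=\bfI'\ps{\Gamma^{2d}},\qquad\bfR=(\bfI\hot\bfI')\ps{\Gamma^{2d}}.\]

\begin{definition}
For non-zero $h\in\bfJ$ and $h'\in\bfJ'$, let $\frkY$ be the set of triples $(Q,Q',t)$ of admissible weights with $t$ good and $h(Q,t)h'(Q',t)\neq0$. To \emph{shrink} $\frkY$ is to multiply $h$ and $h'$ by non-zero elements. For functions on $\frkY$ we write $F\sim F'$ if
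\[F(Q,Q',t)=a(Q,t)\,b(Q',t)\,F'(Q,Q',t)\]
for some nowhere vanishing functions $a$ and $b$, on which no regularity is imposed.
\end{definition}

The points of $\frkY$ of any one weight that occurs are Zariski dense.

\subsection{Local components in families}\label{ssec:32}

Let $S$ consist of $2$ and the primes $l\neq p$ at which $E$, $\bdf$, $\bdg$, $\kappa$ or some $\chi_k$ ramifies. Let $\frkl$ lie above $l\in S$. The monodromy theorem attaches to $\bdf$ a Weil-Deligne representation over $\mathrm{Frac}(\bfI)$. Extend $\bfI$ so that it contains the Frobenius eigenvalues, and decompose the Frobenius semisimplification into indecomposables. By local-global compatibility and temperedness \cite{Car}, for all $Q$ in a Zariski open set $\Pi_{Q,\frkl}$ is induced from fixed unitary discrete series twisted by unramified characters. The values $z_j$ of these characters at a uniformizer are specializations of elements of $\bfI_\CC^\times$, and $|z_j|=1$. The same applies to $\bdg$, with variables $z'$.

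Suppose that $l$ is not split. The factors with constant $z_j$ form a conjugate self-dual representation $\Pi^0$. The operation $*$ permutes the isomorphism classes of the other factors without fixed points. Collecting all copies of one class from each pair, we write $\Pi_{Q,l}=\tau_z\times\Pi^0\times\tau_z^*$. We say that $\tau_z\rtimes\pi^0$ is in \emph{general position} if the cuspidal supports of $\tau_z$, $\tau_z^*$ and $\pi^0$ lie on pairwise disjoint sets of lines. It is then irreducible. Indeed, the part of its Jacquet module supported on the lines of $\tau_z$ is $\tau_z\otimes\pi^0$, and every subquotient contributes to this part because the rank one intertwining operators between distinct lines are invertible.

Suppose that $l$ is split. We include the values of the $t_k$ at $\frkl$ among the variables $z$, and also among the $z'$. Here \emph{general position} means that the characters $\chi_{k,\frkl}$ are distinct and that their lines avoid the cuspidal supports of $\Pi_{Q,\frkl}$ and $\Sigma_{Q',\frkl}$.

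We choose $h,h'$ so that on $\frkY$ general position holds at all $l\in S$, for both families, and for every $\pi^0$ in the Vogan packet of $\Pi^0$ or $\Sigma^0$. This is possible because the $z_j$ in $\tau_z$ are not constant and the Frobenius of a split prime is non-trivial in $\Gamma$. At $p$ general position is automatic, since the unitary characters $\alpha_i,\beta_j,\chi_{k,\frkp}$ have distinct valuations at $p$.

The following lemma is proved in \S\ref{ssec:71}.

\begin{lemma}\label{lem:33}
Let $l\in S$ and $e>0$. Let $\pi_z$ be a family of induced representations of $\U(X)(\QQ_l)$ as above which at $z^0$ is unitary, is in general position, and has a non-zero lift to $\U(Y)$. Then for all unitary $z$ in a Zariski neighbourhood of $z^0$ the lifts $\theta(\pi_z)$ are non-zero and form a family of the same kind. Moreover, the quotient map from $\omega$ can be chosen to have coefficients in $\CC[z^{\pm1}]$ and to be non-zero at each of these $z$.
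\end{lemma}

At split primes we allow twists of characters of $\GL_2$ among the inducing data, and only require that the cuspidal support avoid the line of $\nu_X$.

\subsection{The chain of lifts}

Put $\Pi_0=\Pi_Q$, $\Sigma_0=\Sigma_{Q'}$ and
\[(\Pi_k,\Sigma_k)=\begin{cases}(\Pi_{k-1}\boxplus\chi_k,\ \Sigma_{k-1}\boxplus\chi_k[2])&\text{if $k$ is odd,}\\(\Pi_{k-1}\boxplus\chi_k[2],\ \Sigma_{k-1}\boxplus\chi_k)&\text{if $k$ is even.}\end{cases}\]
The $k$th step inserts the triple $c_k+\frac12,c_k,c_k-\frac12$ in the decreasing list of weights. After $2d$ steps the list has type $\lambda\mu\lambda\cdots\mu\lambda$.

At each stage we mark the $m$th entry of the list with the sign
\begin{equation}\label{tag:31}
(-1)^{m-1}\ \text{ if it belongs to }\Pi_k,\qquad(-1)^m\ \text{ if it belongs to }\Sigma_k.
\end{equation}
An insertion keeps the signs above the new triple, reverses those below it, and gives the triple a single sign. This is the rule (T4). The two signatures are $(r+1,s)$ and $(r,s)$ for even $k$, and are equal for odd $k$. For $k=2d$ all signs are $+$.

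If $L(\frac12,\Pi_Q\times\Sigma_{Q'}^\vee)$ vanishes on all of $\frkY$, there is nothing to interpolate. Until Theorem \ref{thm:52} we assume that it is non-zero at some point $y_0\in\frkY$.

\begin{proposition}\label{prop:34}
There are Hermitian spaces $V_k=V_k'\oplus E$ for even $k$ and skew Hermitian spaces $W_k$ for odd $k$, where $0\leq k\leq2d$, such that after shrinking $\frkY$ around $y_0$ the following holds at each of its points. There are cuspidal representations $\pi_k,\sigma_k$ of multiplicity one, on $\U(V_k),\U(V_k')$ for even $k$ and both on $\U(W_k)$ for odd $k$, such that
\begin{enumerate}
\item $\pi_k$ depends only on $(Q,t)$, and $\sigma_k$ only on $(Q',t)$;
\item $\pi_k$ and $\pi_{k+1}$ are lifts of each other, and so are $\sigma_k$ and $\sigma_{k+1}$;
\item their parameters are twists of $\Pi_k$ and $\Sigma_k$, both by $\kappa^{k/2}$ if $k$ is even;
\item they are spherical outside $S\cup\{p\}$, form families as in \S\ref{ssec:32} at $l\in S$, and are the discrete series with signs \eqref{tag:31} at $\infty$.
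\end{enumerate}
In particular $V_{2d}$ is positive definite.
\end{proposition}

\begin{proof}
We first fix the splittings. Let $k=2j$ and $N=n+3j=\dim V_k'$. For the pairs $(V_k',W_{k+1})$ and $(V_{k+2}',W_{k+1})$ take $(\nu_V,\nu_W)$ to be
\[(\chi_{k+1}\kappa^j,\ \kappa^N)\qquad\text{and}\qquad(\chi_{k+2}\kappa^{j+1},\ \chi_{k+2}\chi_{k+1}^{-1}\kappa^N).\]
For $V_k$ and $V_{k+2}$ multiply $\nu_W$ by $\kappa$. Then (T1) gives (3). The $L$-value in Proposition \ref{prop:21} is a product of values at $1$ or $\frac32$ of twists of $\Pi_Q$ or $\Sigma_{Q'}$, of values of non-trivial unitary Hecke $L$-functions at points $\geq1$, and of the values $L^S(\frac12,\chi_i\chi_{i'}^{-1})$ with $i-i'$ odd. It is finite and non-zero because $t$ is good.

Now work at $y_0$. The Gan-Gross-Prasad conjecture, proved in \cite{BLZZ}, gives $V_0,\pi_0,\sigma_0$ with non-zero period. They have multiplicity one by \cite{Mok,KMSW}. Each local Vogan packet has exactly one distinguished member \cite{BP20}. Outside $S\cup\{p\}$ this is the spherical one \cite[Theorem 2.12]{NH}, and at $\infty$ it is given by \eqref{tag:31}, which is the interlacing relation of \cite{He}.

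Suppose that stage $k$ has been constructed and has non-zero period. One of the two representations, $\pi_k$ for even $k$ and $\sigma_k$ for odd $k$, is to be lifted with $e=1$. Choose the new space locally: at $\infty$ by \eqref{tag:31}, unramified wherever the data so far and $\chi_{k+1}$ are unramified, and elsewhere so that the lift is non-zero. By (T2) both choices are allowed at $q_{k+1}$, and one of them makes the collection global. By Proposition \ref{prop:21} the lift is non-zero and lifts back. Hence \eqref{tag:21} is non-zero. Integrating in the other order, we see that the lift with $e=2$ of the other representation is non-zero, and that stage $k+1$ has non-zero period. Proposition \ref{prop:21}(2) completes the induction at $y_0$.

At any other point of $\frkY$ define $\pi_0$ and $\sigma_0$ locally by (4), with the same $\pi^0$ and $\sigma^0$ as at $y_0$. Since $\Pi_Q$ and $\Sigma_{Q'}$ are cuspidal, these representations are cuspidal of multiplicity one \cite{Mok,KMSW}. After shrinking $\frkY$, all the successive local lifts are non-zero by (T1), (T3), (T4) and Lemma \ref{lem:33}. So Proposition \ref{prop:21} applies at every step.
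\end{proof}

Let $\scra_k$ be the space $\scra$ or $\scra^\circ$ of \S\ref{ssec:24} formed with $\pi_k,\sigma_k$. Let $\scrp_k$ be its period and $H_k$ the group of integration. A \emph{chain} at $v$ is a sequence $w_k\in\scra_{k,v}$ in which consecutive vectors are linked. Any vector at either end extends to a chain. Outside $S\cup\{p,\infty\}$ we normalize the theta maps so that the spherical vectors form a chain. At $\infty$ we scale them so that the product of the local theta maps is the global one. Then for a chain at every place
\begin{equation}\label{tag:32}
\scrp_0(\otimes_vw_{0,v})=\scrp_1(\otimes_vw_{1,v})=\dots=\scrp_{2d}(\otimes_vw_{2d,v}).
\end{equation}
Each theta map involves only one of the two families, so rescaling it is harmless for the relation $\sim$.

\section{The central value formula}

\subsection{The Ichino-Ikeda formula}

Define a quadratic form on $\scra_{0,v}$ by
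\[\scri_v(w)=\int_{H_0(\QQ_v)}\langle hw,Jw\rangle\,\d h.\]
By multiplicity one, the operator $(J\varphi)(g)=\overline{\varphi(\bar g)}$ preserves $\pi_0$ and $\sigma_0^\vee$, and on each of them it is the product of the local operators $J$ up to a scalar. Moreover $\scrp_0(\varphi)=\overline{\scrp_0(J\varphi)}$. The adjoint $L$-values and the normalizations of the pairings depend on one family only. Hence the Ichino-Ikeda formula \cite{NH,BLZZ} reads
\begin{equation}\label{tag:41}
\scrp_0(\otimes_vw_v)^2\sim L^{S,p,\infty}\bigl(\half,\Pi_Q\times\Sigma_{Q'}^\vee\bigr)\prod_{v\in S\cup\{p,\infty\}}\scri_v(w_v),
\end{equation}
where $w_v$ is the spherical vector at the remaining places and the implied factor does not depend on the $w_v$.

\subsection{The open orbit}\label{ssec:42}

Let $G=\GL_{N+1}\times\GL_N$, with diagonal subgroup $H=\GL_N$ and lower triangular Borel subgroup $\bar B$. There is $\varsigma\in G(\ZZ)$ such that $(b,h)\mapsto b\varsigma h$ identifies $\bar B\times H$ with a dense open subset of $G$ \cite[Lemma 1.1]{LLSS}. For $1\leq m\leq2N+1$ put $\rho_m=\frac{m-N-1}2$, and define characters $e_m$ of $\bar B$ by
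\[e_{2i-1}(b,b')=b_{ii},\qquad e_{2i}(b,b')=(b'_{N+1-i,N+1-i})^{-1}.\]

For characters $\xi=(\xi_1,\dots,\xi_{2N+1})$ of a local field, let $I(\xi)$ be the principal series of functions on $G$ that transform under $\bar B$ by $\prod_m(\xi_m|\cdot|^{\rho_m})\circ e_m$. In the products below $m$ is odd and $m'$ is even. Put
\[L(s,\xi)=\prod_{m,m'}L(s,\xi_m\xi_{m'}^{-1}),\qquad C(\xi)=L(s,\xi)\prod_{m<m'}\gamma(s,\xi_m\xi_{m'}^{-1})\Big|_{s=1/2}.\]
For $f\in I(\xi)$ let $Z(s,f)$ be the Rankin-Selberg integral of its Jacquet integral, and $Z^\circ(f)$ the value of $Z(s,f)/L(s,\xi)$ at $\frac12$. The main theorem of \cite{LLSS} states that
\begin{equation}\label{tag:42}
\Lambda(f):=\int_Hf(\varsigma h)\,\d h=\pm C(\xi)Z^\circ(f),
\end{equation}
provided that the real exponent of $\xi_m\xi_{m'}^{-1}$ is less than $\frac12$ for $m<m'$ and greater than $-\frac12$ for $m>m'$. The sign is a monomial in the numbers $\xi_i(-1)$.

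Divide $\{1,\dots,2N+1\}$ into \emph{blocks} of one or three consecutive integers. Let $\bar P\supset\bar B$ be the parabolic subgroup whose Levi subgroup has one factor $\GL_2$ for the two outer members of each triple. For each block $\frkb$ the character $e_\frkb=\prod_{m\in\frkb}e_m$ extends to $\bar P$.

\begin{lemma}\label{lem:41}
Each $e_\frkb$ is trivial on $\bar P\cap\varsigma H\varsigma^{-1}$.
\end{lemma}

\begin{proof}
If $r_1\geq\dots\geq r_{2N+1}$, then by the branching law the algebraic induction of $\prod e_m^{r_m}$ has a non-zero $H$-fixed vector, which cannot vanish at $\varsigma$. If $r_m$ is constant on blocks, this vector is equivariant under $\bar P$, so the character is trivial on $\bar P\cap\varsigma H\varsigma^{-1}$. Apply this to $(1,\dots,1,0,\dots,0)$.
\end{proof}

\subsection{Test vectors}\label{ssec:43}

Now let $N=n+3d$, and identify $\U(V_{2d})\times\U(V_{2d}')$ with $G$ over $E$. The list $a_1>\dots>a_{2N+1}$ of the Harish-Chandra parameters of $\pi_{2d}$ and $\sigma_{2d}$ is divided into blocks by the inserted triples. The integers $r_m=a_m+\rho_m$ are non-increasing and constant on blocks. Let $r_\frkb$ and $\rho_\frkb$ be the values at the centre of $\frkb$, and let $\xi_\frkb$ be $\kappa_\frkp^d$ times the corresponding character $\alpha_i$, $\beta_j$ or $\chi_{k,\frkp}$. Define characters of $\bar P$ by
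\[\delta^\sm=\prod_\frkb(\xi_\frkb|\cdot|^{\rho_\frkb})\circ e_\frkb,\qquad\delta^\alg=\prod_\frkb e_\frkb^{r_\frkb}.\]
Then $\scra_{2d,p}$ is the unnormalized smooth induction of $\delta^\sm$, and $\scra_{2d,\infty}$ is the algebraic induction of $\delta^\alg$.

Let $\bfP\in\scra_{2d,\infty}$ be the $H$-fixed vector with $\bfP(\varsigma)=1$. Let $\phi\in\scra_{2d,p}$ be supported on $\bar P\varsigma H(\ZZ_p)$ and equal to $1$ on $\varsigma H(\ZZ_p)$. It exists by Lemma \ref{lem:41}.

For $l\in S$ let $\calr_l$ and $\calr_l'$ be the local rings of $\CC[z^{\pm1}]$ and $\CC[z^{\prime\pm1}]$ at the points given by $y_0$. We shrink $\frkY$ whenever this is needed to specialize finitely many of their elements. The next two propositions are proved in Section \ref{sec:7}, and the third in Appendix \ref{sec:a}.

\begin{proposition}\label{prop:42}
For $l\in S$ there is a chain $w_{k,l}$ with coefficients in $\calr_l\otimes_\CC\calr_l'$ such that $\scri_l(w_{0,l})\sim L(\frac12,\Pi_{Q,l}\times\Sigma_{Q',l}^\vee)$.
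\end{proposition}

\begin{proposition}\label{prop:43}
Let $\ell_k$ be $H_k(\QQ_p)$-invariant functionals on $\scra_{k,p}$ which agree on linked vectors. Write $\ell_0=c\,Z(\frac12,\cdot)$. Then
\[\ell_{2d}(\phi)\sim c\prod_{\lambda_i>\mu_j}\gamma\bigl(\half,\alpha_i\beta_j^{-1}\bigr)^{-1}.\]
\end{proposition}

\begin{proposition}\label{prop:44}
If $w_{k,\infty}$ is a chain ending in $\bfP$, then $\scri_\infty(w_{0,\infty})\sim L(\frac12,\Pi_{Q,\infty}\times\Sigma_{Q',\infty}^\vee)$.
\end{proposition}

Let $\varphi\in\scra_{2d}$ have the components $\bfP$, $\phi$, $w_{2d,l}$ $(l\in S)$, and be spherical elsewhere. Put
\[L^*(Q,Q')=\cale_p(\Pi_Q,\Sigma_{Q'})L\bigl(\half,\Pi_Q\times\Sigma_{Q'}^\vee\bigr).\]

\begin{theorem}\label{thm:45}
$\scrp_{2d}(\varphi)^2\sim L^*(Q,Q')$.
\end{theorem}

\begin{proof}
Use the above chains away from $p$, and put $\ell_k(w)=\scrp_k(w\otimes\bigotimes_{v\neq p}w_{k,v})$. By \eqref{tag:32} these functionals satisfy the hypothesis of Proposition \ref{prop:43}. The splitting lemma \cite[Proposition 4.10]{Z2} writes $\scri_p(w)$ as a product of two Rankin-Selberg integrals. The local functional equation \cite{JPSS} relates the second to the first, as in \cite[\S7.7]{HHY}, and gives
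\[\scri_p(w)\sim Z\bigl(\half,w\bigr)^2\prod_{i,j}\gamma\bigl(\half,\alpha_i\beta_j^{-1}\bigr).\]
By \eqref{tag:41} and Propositions \ref{prop:42} and \ref{prop:44} we get
\[c^2\sim\frac{L\bigl(\frac12,\Pi_Q\times\Sigma_{Q'}^\vee\bigr)}{L\bigl(\frac12,\Pi_{Q,p}\times\Sigma_{Q',p}^\vee\bigr)}\prod_{i,j}\gamma\bigl(\half,\alpha_i\beta_j^{-1}\bigr).\]
Now apply Proposition \ref{prop:43} and the identity $\gamma(\frac12,\xi)\gamma(\frac12,\xi^{-1})=\xi(-1)$.
\end{proof}

\part{$p$-adic Theory}

\section{Construction of theta elements}

\subsection{Families on definite unitary groups}

We treat $\pi=\pi_{2d}$, the case of $\sigma_{2d}^\vee$ being identical. In this subsection $G$ and $\bar P$ denote the $\QQ_p$-points of the first factors of the groups in \S\ref{ssec:43}. Let $P=MU$ be the opposite parabolic subgroup, $U_0=U(\ZZ_p)$, and $M^+=\{m\in M\mid mU_0m^{-1}\subset U_0\}$. By Definition \ref{def:11}(2) the characters $\delta^\sm\delta^\alg$ of $M$ are the specializations of a continuous character $\boldsymbol\delta:M\to\bfJ^\times$.

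Choose a neat tame level $K^p$, hyperspecial outside $S$, which fixes the vectors $w_{2d,l}$. Put $\mathcal X=\U(V_{2d})(\QQ)\backslash\U(V_{2d})(\AA_{\rm f})/K^p$, a compact space. For a profinite $\bfJ$-module $B$ let $\bfS(B)$ consist of the continuous $U_0$-invariant functions $F:\mathcal X\to B$ such that
\[\sum_{u\in U_0/mU_0m^{-1}}F(xum)=\boldsymbol\delta(m)F(x)\qquad(m\in M^+).\]
We need two results of Emerton on the functor $\mathrm{Ord}_P$: it preserves admissibility, and it is right adjoint to induction from $\bar P$ \cite[Theorems 3.3.3 and 4.4.6]{Eme}.

The functor $\bfS$ is represented by a quotient $\mathcal D$ of $\bfJ\ps{\mathcal X}$. By the first result $\bfS(B)$ is finite when $B$ is the residue field. So $\mathcal D$ is finitely generated over $\bfJ$ by Nakayama's lemma.

Let $\Ind_{\bar P}^G\boldsymbol\delta$ be the continuous induction, and $f_0$ its element supported on $\bar PU_0$ and equal to $1$ on $U_0$. Applying the second result modulo each open ideal, we attach to $F\in\bfS(\bfJ)$ a unique continuous $G$-map
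\[\iota_F:\Ind_{\bar P}^G\boldsymbol\delta\to C(\mathcal X,\bfJ),\qquad\iota_F(f_0)=F.\]
Its formation commutes with specialization.

Put $\bfJ^\circ=\bfJ_\CC[1/h]$. The $K^p$-invariants of $\pi^{p,\infty}$ are the specializations of a free $\bfJ^\circ$-module $\boldsymbol\pi$ of finite rank with an action of the Hecke algebra away from $p$. At $l\in S$ this is Proposition \ref{prop:34}(4), and at the other primes the Hecke eigenvalues are given by the characteristic polynomials of Frobenius.

The \emph{$p$-adic avatar} of $f\in\pi$ is the function $x\mapsto f(x\,x_{p,\infty})$, where $x_{p,\infty}$ is the $p$-component of $x$ acting on the algebraic representation $\pi_\infty$. Multiplication of functions embeds $\pi_p\otimes\pi_\infty$ in the specialization of $\Ind_{\bar P}^G\boldsymbol\delta$, and the image contains $f_0$.

\begin{proposition}\label{prop:51}
After shrinking $\frkY$ there is a Hecke equivariant map $\bfF:\boldsymbol\pi\to\bfS(\bfJ)\otimes_\bfJ\bfJ^\circ$ such that at each $(Q,t)$ the map $u\otimes f\mapsto\iota_{\bfF(u)}(f)$, restricted to $f\in\pi_p\otimes\pi_\infty$, is a non-zero multiple of the map that takes a form to its $p$-adic avatar.
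\end{proposition}

\begin{proof}
Let $\mathcal N$ be the tensor product of $\mathcal D$ and $\boldsymbol\pi$ over $\bfJ$ and the Hecke algebra. It is a finitely generated $\bfJ^\circ$-module. The avatars of the forms $u\otimes f_0$ define a non-zero functional on its fibre at each $(Q,t)$. These points are Zariski dense, so $\mathcal N$ is not torsion and has a non-zero map to $\bfJ^\circ$. This map is $\bfF$, and we shrink $\frkY$ so that its specializations are non-zero.

A $G$-map $\pi_p\otimes\pi_\infty\to C(\mathcal X,\overline\QQ_p)$ takes values in locally algebraic vectors, which are the avatars of automorphic forms. Thus each specialization of $\bfF$ gives an automorphic realization of $\pi$, and multiplicity one finishes the proof.
\end{proof}

\subsection{The theta element}

\begin{theorem}\label{thm:52}
After shrinking $\frkY$ there is $\Theta\in\bfR$ such that $\Theta^2\sim L^*$.
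\end{theorem}

\begin{proof}
If $L^*$ vanishes on $\frkY$, take $\Theta=0$. Otherwise the preceding constructions apply. Write the component of $\varphi$ away from $p$ and $\infty$ as a finite sum $\sum_iu_i\otimes u_i'$, where $u_i\in\boldsymbol\pi$ and $u_i'$ lies in the analogous module for $\sigma_{2d}^\vee$. This is possible by Proposition \ref{prop:42}. Let $\bfF'$ be the analogue of $\bfF$. After clearing denominators in $\bfF$ and $\bfF'$ separately, $F=\sum_i\bfF(u_i)\otimes\bfF'(u_i')$ is an $\bfR$-valued eigenform on the product group.

The character $\boldsymbol\delta$ of the product is a product of characters composed with the $e_\frkb$. By Lemma \ref{lem:41} its continuous induction contains a function $\boldsymbol\phi$ supported on $\bar P\varsigma H(\ZZ_p)$ and equal to $1$ on $\varsigma H(\ZZ_p)$. Then $\iota_F(\boldsymbol\phi)$ is right invariant under an open compact subgroup $K_H$ of $H_{2d}(\AA_{\rm f})$. Put
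\[\Theta=\sum_{x\in H_{2d}(\QQ)\backslash H_{2d}(\AA_{\rm f})/K_H}\iota_F(\boldsymbol\phi)(x)\in\bfR.\]
The specialization of $\boldsymbol\phi$ is $\phi\cdot\bfP$. Since $\bfP$ is fixed by $H$, the form $\varphi$ agrees with its avatar on $H_{2d}(\AA_{\rm f})$. Proposition \ref{prop:51} therefore gives $\Theta\sim\scrp_{2d}(\varphi)$, and we conclude by Theorem \ref{thm:45}.
\end{proof}

\section{Proofs of the main theorems}

\subsection{Elimination of the auxiliary variables}\label{ssec:61}

Suppose that non-zero elements $\scrl_1,\scrl_2$ of $\bfI\hot\bfI'$ satisfy $\scrl_1^2=a(Q)b(Q')\scrl_2^2$, with $ab\neq0$, on a product of Zariski dense sets. Take $(Q_1,Q_1')$ in this product with $\scrl_2(Q_1,Q_1')\neq0$. Then
\begin{multline}\label{tag:61}
\scrl_1(Q,Q')\scrl_1(Q_1,Q_1')\scrl_2(Q,Q_1')\scrl_2(Q_1,Q')\\
=\scrl_2(Q,Q')\scrl_2(Q_1,Q_1')\scrl_1(Q,Q_1')\scrl_1(Q_1,Q').
\end{multline}
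Indeed, the squares of the two sides agree on a dense set, so the sides agree up to a constant sign, which is $+$ at $(Q_1,Q_1')$. This proves the uniqueness in Theorem \ref{thm:11}.

If $\Theta=0$, put $\scrl=0$. Otherwise choose $(Q_1,Q_1',t_1)\in\frkY$ at which $\Theta\neq0$, and put
\[\scrl=\Theta(\cdot,\cdot,t_1)\in\bfI\hot\bfI'.\]
Because $L^*$ does not depend on $t$, the identity \eqref{tag:61} holds with $\scrl_1=\Theta(\cdot,\cdot,t)$ and $\scrl_2=\scrl$ for a dense set of $t$ of the same weight as $t_1$. Hence it holds for all $t$. Multiply $h$ by $\scrl(Q,Q_1')\Theta(Q,Q_1',t)\Theta(Q_1,Q_1',t)$ and $h'$ by $\scrl(Q_1,Q')\Theta(Q_1,Q',t)$. Then $\scrl^2\sim L^*$ on $\frkY$, in all weights. Put
\[\frkU=\{Q\in\frkX\mid h(Q,\cdot)\neq0\},\qquad\frkU'=\{Q'\in\frkX'\mid h'(Q',\cdot)\neq0\}.\]
Given $c$ and finitely many points of $\frkU$ and $\frkU'$, some good $t$ of weight $c$ makes $h$ and $h'$ non-zero at all of them. We obtain:
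\begin{itemize}
\item[$(*)$] On any finite set of pairs in $\frkU\times\frkU'$ whose weights are admissible with a common $c$, we have $\scrl^2=a(Q)b(Q')L^*$ with $ab\neq0$.
\end{itemize}

In particular $\scrl$ and $L^*$ have the same zeros among the pairs in question, and we may assume $\scrl\neq0$. Join $Q$ to $Q'$ by an edge if their weights are spaced of type $\bfw$ and $\scrl(Q,Q')\neq0$. Put $R=\scrl^2/L^*$ on the edges. For fixed weights $(\lambda,\mu)$ this graph is connected, since $\scrl(Q,\cdot)$ and $\scrl(\cdot,Q')$ are non-zero. By $(*)$ the alternating product of $R$ around each of its cycles is $1$. Therefore
\begin{equation}\label{tag:62}
\scrl(Q,Q')^2=a_{\lambda\mu}(Q)\,b_{\lambda\mu}(Q')\,L^*(Q,Q')
\end{equation}
at all points of $\frkU\times\frkU'$ of weight $(\lambda,\mu)$, where $a_{\lambda\mu}$ and $b_{\lambda\mu}$ are unique up to constants.

\subsection{Proof of Theorem \ref{thm:11}}\label{ssec:62}

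It remains to glue the periods in \eqref{tag:62}. Let $\mathcal W$ be the set of spaced pairs of type $\bfw$, and let $\varepsilon_i$ denote the unit vectors.

Consider any set of lattice points defined by inequalities $x_i-x_{i+1}\geq d_i$ and by bounds on single coordinates. It is closed under coordinatewise maxima. If $x\leq y$ both lie in it, we can pass from $x$ to $y$ within it by unit steps, always raising the first coordinate that is too small. So the set is connected by unit steps. The fibres of $\mathcal W$ over $\lambda$ or $\mu$, their intersections, and the projections of $\mathcal W$ are all of this kind.

A unit step moves only one end of each gap, so the old and new gaps are nested. Hence two pairs in $\mathcal W$ that differ by a unit step admit a common $c$. The same holds for the four pairs obtained by one step in $\lambda$ and one in $\mu$. By $(*)$ and connectedness, $a_{\lambda\mu}$ is independent of $\mu$ up to a constant, and $b_{\lambda\mu}$ is independent of $\lambda$ up to a constant. Thus
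\[R(Q,Q')=a(Q)b(Q')\varrho(\lambda,\mu)\]
for a function $\varrho$ on $\mathcal W$. Applying $(*)$ to the four pairs, we see that $\varrho(\lambda+\varepsilon_i,\mu)/\varrho(\lambda,\mu)$ does not depend on $\mu$.

Take a unit edge or a unit square in the projection of $\mathcal W$ to $\lambda$. Each gap of $\lambda$ is narrowest at one of its vertices, so a single $\mu$ is compatible with all the vertices. The above ratios are therefore defined on every edge, and their product around every square is $1$. By induction on the length, any two increasing paths with the same ends differ by squares, and any two points have a common upper bound. Hence the ratios are those of a function $\varrho_1(\lambda)$. Then $\varrho/\varrho_1$ depends only on $\mu$, and $\scrl^\bfw_{\bdf,\bdg}=\scrl$ has the required property. \qed

\subsection{Proof of Theorem \ref{thm:12}}

Write characters of $\Gamma$ additively. The twists of $\Pi$ and of $\Sigma$ by characters of finite order are ordinary families over $\calo\ps\Gamma$, for which \S\ref{ssec:32} requires only an extension of $\calo$. By \eqref{tag:62} there is $\scrl\in\calo\ps{\Gamma^2}$ such that
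\begin{equation}\label{tag:63}
\scrl(u,v)^2=a(u)b(v)L^*(u-v)
\end{equation}
for all $u$ and $v$ of finite order outside a finite set. Every character of finite order is such a difference $u-v$, so we may assume $\scrl\neq0$. Divide $\scrl$ by a constant and by linear factors in one variable so that it is non-zero modulo the uniformizer and vanishes identically on no line $u=u_0$ or $v=v_0$.

For $g$ of finite order, $\scrl(u+g,v+g)$ also satisfies a relation \eqref{tag:63}. By \eqref{tag:61} and unique factorization it equals $\scrl(u,v)$ times a unit in $u$ and a unit in $v$. So the zero set of $\scrl$ is stable under these translations, and is a finite union of lines $u-v=w_0$. Dividing out these lines, we write $\scrl=\scrl_0(u-v)\,\mathbf e(u,v)$. The same argument shows that $\mathbf e$ has no zeros, so it is a unit.

The cross ratio $\mathbf e(u,v)\mathbf e(u',v')/\mathbf e(u,v')\mathbf e(u',v)$ is invariant under simultaneous translation of its four variables. It follows that
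\[\mathbf c(u,v)=\frac{\mathbf e(u,-v)\,\mathbf e(0,0)}{\mathbf e(u,0)\,\mathbf e(0,-v)}\qquad\text{satisfies}\qquad\frac{\mathbf c(u+g,v)}{\mathbf c(g,v)}=\frac{\mathbf c(u,g+v)}{\mathbf c(u,g)}.\]
This cocycle is symmetric, because a divisible torsion group has no non-trivial bicharacter. It defines a commutative extension of each $\mu_{p^m}$ by $\mathbb G_m$. The splittings form a torsor under the Cartier dual $\ZZ/p^m\ZZ$, and this torsor is trivial over $\WW$. Taking the limit of these finite sets, we get $\mathbf e_0\in\WW\ps\Gamma^\times$ with $\mathbf c(u,v)=\mathbf e_0(u+v)/\mathbf e_0(u)\mathbf e_0(v)$. Thus \eqref{tag:63} holds, with new $a$ and $b$, for $\scrl_1(u-v)$, where $\scrl_1=\scrl_0\mathbf e_0$.

Now $\scrl_1$ and $L^*$ have the same zeros among characters of finite order. Away from them put $R=\scrl_1^2/L^*$. Then $R(w+g)/R(w)=a(u+g)/a(u)$ for almost all $u$. This ratio is independent of $w$ and multiplicative in $g$, so it equals $g(\gamma)$ for some $\gamma\in\Gamma$. As $p$ is odd, we can put $\scrl_{\Pi,\Sigma}=[\gamma^{-1/2}]\scrl_1$. \qed

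\part{Local Computations}

\section{The non-archimedean computation}\label{sec:7}

\subsection{Proof of Lemma \ref{lem:33}}\label{ssec:71}

Suppose that $l$ is not split and that $\tau_z$ is a representation of $\GL_a(E_l)$. We take $X=V$; for $X=W$ pass to contragredients. Let $X_0$ and $Y_0$ be obtained by removing $a$ hyperbolic planes. Kudla's filtration (\cite{Kud}, \cite[Chapter 3]{MVW}) describes the Jacquet module of $\omega$ with respect to $\GL_a\times\U(X_0)$. It has a submodule $\Omega$ which, up to twists, is induced to $\U(Y)$ from $\cals(\GL_a)\otimes\omega_{X_0,Y_0}$, and which is zero if $Y_0$ does not exist. The quotient by $\Omega$ has a finite filtration whose pieces, as representations of $\GL_a$, are induced from a Levi subgroup with one block acting by a fixed character on the line of $\nu_X$.

That line is conjugate self-dual, so $\tau_{z^0}$ avoids it. Hence some element $\frkz$ of the Bernstein centre of $\GL_a$ kills the quotient and is non-zero on $\tau_{z^0}$. It follows that the quotient map at $z^0$ is non-zero on $\Omega$. Thus $Y_0$ exists and $\pi^0$ has a non-zero lift to it.

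Compose $\frkz$ with the map on $\Omega$ given by integration against $\tau_z$ and by the quotient map for $\pi^0$. Frobenius reciprocity gives an equivariant map
\[\omega\to(\tau_z\rtimes\pi^0)\boxtimes\bigl(\tau_z\nu_X^{-1}\nu_Y\rtimes\theta(\pi^0)\bigr)^\vee.\]
It has coefficients in $\CC[z^{\pm1}]$ and is non-zero whenever $\frkz$ is non-zero on $\tau_z$. The new family is in general position, because up to the twist the cuspidal support of $\theta(\pi^0)$ differs from that of $\pi^0$ only on a conjugate self-dual line.

If $l$ is split, argue in the same way with $\omega$ itself, the Bernstein centre of $\GL(X)$, and the submodule of functions supported on maps of maximal rank. \qed

\subsection{Proof of Proposition \ref{prop:42}}

Put $\calr=\calr_l\otimes_\CC\calr_l'$. This is a localization of a Laurent polynomial ring. It is factorial, and each of its units is a function of $z$ times a function of $z'$. Let $L$ be the central $L$-factor. By Lemma \ref{lem:33} and Nakayama's lemma the theta maps are surjective over $\calr_l$ or $\calr_l'$. So it suffices to find $w_{0,l}$.

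The special fibres of our families are irreducible. Hence at each level the Hecke algebra over $\calr_l$ maps onto the full endomorphism algebra. In particular the family twisted by $g\mapsto\bar g$, which has the same traces as the contragredient family, is isomorphic to it over $\calr_l$. We may therefore scale the bilinear form $\langle w,Jw'\rangle$ on each of the two factors so that it is perfect over the local ring.

We claim that the values of the bilinear form
\[B(w,w')=L^{-1}\int_{H_0(\QQ_l)}\langle hw,Jw'\rangle\,\d h\]
lie in $\calr$ and generate the unit ideal. The Rankin-Selberg integrals of flat sections, divided by the $L$-factor, are Laurent polynomials \cite[\S4]{CPS}. They have no common zero where both representations are irreducible \cite{JPSS}. So they generate the unit ideal of $\calr$.

The invariant pairing on a Whittaker model and the Flicker-Rallis functional are integrals over mirabolic subgroups. By the Iwasawa decomposition they are sums, over a lattice cone, of sequences that satisfy linear recurrences over $\CC[z^{\pm1}]$. These sums converge near unitary $z$. Hence both are defined over $\calr_l$, and both are non-zero at its closed point. For split $l$ the claim now follows from the splitting lemma.

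For non-split $l$ we compare relative characters. On the general linear side the relative character is $f'\mapsto Z(\frac12,f'\cdot b)$, where $b$ is the generalized vector that represents the product of the two Flicker-Rallis functionals. The vectors $f'\cdot b$ span the whole family over $\calr$, so the values of this character, divided by $L$, generate the unit ideal. On the unitary side, every unitary member in general position is distinguished. This holds at $y_0$, and the root numbers that select the distinguished member \cite{BP15} are not affected by $\tau_z\oplus\tau_z^*$. For a distinguished tempered representation the two relative characters agree on matching functions, up to a constant independent of the representation \cite[Theorem 5.4.1]{BP21}, and every function on either side has a match \cite{Z1}. Finally, the values of the unitary relative character span the same $\calr$-module as those of $L\cdot B$, by the surjectivity of the Hecke algebra. This proves the claim.

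Local multiplicity one shows that $B$ is symmetric of rank one. Write $B=c\,\ell\otimes\ell$, where the values of $\ell$ lie in $\calr$ and have no common factor. By the claim, $c$ is a unit and $\ell$ is surjective. Any $w_{0,l}$ with $\ell(w_{0,l})=1$ will do. \qed

\subsection{Proof of Proposition \ref{prop:43}}

We suppress the twists by the splitting characters, which do not affect the formulas. We regard Schwartz functions and vectors of unitarily induced representations as half-densities, so that no modulus characters appear.

Let $\dim X<\dim Y$ and let $\tau$ be a representation of $\GL(X)$. Its lift has two models: the space $I^\Inj(\tau)$ of $\GL(X)$-equivariant $\tau$-valued functions on the injections $X\to Y$, and the similar space $I^\Sur(\tau)$ on the surjections $Y\to X$. By general position the standard intertwining operators between them are isomorphisms. They have the form
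\begin{equation}\label{tag:71}
(MF)(x)=\int_{yx=1}F(y),\qquad(MF')(y)=\int_{yx=1}F'(x),
\end{equation}
and these integrals have compact support if the function is supported where $yx$ is invertible. By (T3) the theta maps are given on functions supported in maximal rank by the obvious integrals, up to harmless scalars.

\smallskip\noindent\emph{Step 1: $k$ is even.}
Write $V=V_k$, $W=W_{k+1}$, and $x=(x',x_0)\in\Hom(V',W)\oplus W=\Hom(V,W)$. Let $F\in I^\Inj(\pi_k)$ and $u\in\sigma_k^\vee$, and let $\Phi$ be supported on the injective maps. The two images of $F\otimes\Phi\otimes u$ are $\int\Phi(x)F(x)\otimes u\in\scra_k$ and $F\otimes F'\in\scra_{k+1}$, where
\[F'(x',x_0)=\int_{\GL(V')}\Phi(x'h,x_0)\,\sigma_k^\vee(h)u\,\d h.\]
Such $F'$ span the elements of $I^\Inj(\sigma_k^\vee)\otimes\cals(W)$ supported on injective $x$. The invariance of $\ell_k$ gives
\[\ell_{k+1}(F\otimes F')=\int_{\Inj(V,W)/\GL(V')}\ell_k\bigl(F(x)\otimes F'(x)\bigr).\]
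Now use \eqref{tag:71} to pass to the model $I^\Sur(\pi_k)$. The triples $(\ker y,\mathrm{im}\,x',x_0)$ with $yx$ invertible form an open $\GL(W)$-orbit with stabilizer $\GL(V')\times\GL_1$. On sections supported in this orbit, $\ell_{k+1}$ is the integral of $\ell_k$ over the orbit.

\smallskip\noindent\emph{Step 2: $k$ is odd.}
Write $W=W_k$ and $V=V_{k+1}$. Let $u\in\pi_k$ and $F'\in I^\Sur(\sigma_k^\vee)$, and let $\Phi$ be supported where $x'$ is surjective. The two images of $u\otimes\Phi\otimes F'$ are $u\otimes\int F'(x')\otimes\Phi(x',\cdot)$ and $F\otimes F'$, where
\[F(x)=\int_{\GL(W)}\Phi(g^{-1}x)\,\pi_k(g)u\,\d g.\]
Hence for all $F\in I^\Sur(\pi_k)$ supported where $x'$ is surjective,
\[\ell_{k+1}(F\otimes F')=\int_{\GL(W)\backslash\Sur(V',W)}\ell_k\bigl(F(x',\cdot)\otimes F'(x')\bigr).\]
Use \eqref{tag:71} to pass to the model $I^\Inj(\sigma_k^\vee)$, on injections $y:W\to V'$. The pairs $(\ker x,\mathrm{im}\,y)$ with $x'y$ invertible form an open $\GL(V')$-orbit. Such a pair amounts to a decomposition $V'=\ker x'\oplus\mathrm{im}\,y$ together with a vector $x_0$ of the second summand, provided that we treat $x_0$ as the variable of $\cals(W)$ and take the orbit of the decomposition. The stabilizer of the decomposition is $\GL_1\times\GL(W)$, and $\ell_{k+1}$ is again the integral of $\ell_k$.

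\smallskip\noindent\emph{Step 3: iteration.}
In both cases, when we use the model $I^\Sur$ for $\pi_{k+1}$ and $I^\Inj$ for $\sigma_{k+1}^\vee$, the sections supported in a fixed open set form the compact induction of $\scra_k$ from $H_k\times\GL_1$ to $H_{k+1}$, and $\ell_{k+1}=\int\ell_k$ on it.

Write $\scra_{0,p}=I(\xi^0)$ with $\xi^0=(\alpha_1,\beta_1,\dots,\beta_n,\alpha_{n+1})$. Put $L_0=L(\frac12,\xi^0)$. By \eqref{tag:42} we have $\ell_0\sim c\,L_0C(\xi^0)^{-1}\Lambda$. Let $\xi'$ be the sequence $\xi^0$ followed by the triples
\[(\chi_k|\cdot|^{-1/2},\ \chi_k,\ \chi_k|\cdot|^{1/2})\qquad(k=1,\dots,2d),\]
and let $\bar P'$ be the associated parabolic subgroup. The models above realize $\scra_{2d,p}$ as an induction from $\bar P'$. By induction on $k$, on sections supported in the open $H$-orbit of $\bar P'\backslash G$ the functional $\ell_{2d}$ is $c\,L_0C(\xi^0)^{-1}$ times the integral over that orbit, up to $\sim$. A change of base point of the orbit multiplies this integral by a value of the inducing character at a fixed element, which is harmless.

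Integration over $\bar B\backslash\bar P'$ gives a surjection $q':I(\xi')\to\scra_{2d,p}$. The stabilizer $T=H\cap\varsigma^{-1}\bar P'\varsigma$ acts simply transitively on the part of the fibre over $\varsigma$ that lies in $\bar B\varsigma H$. By Lemma \ref{lem:41}, if $f$ is supported in $\bar B\varsigma H$, then
\begin{equation}\label{tag:72}
q'(f)(\varsigma h)=\int_Tf(\varsigma th)\,\d t
\end{equation}
for a fixed Haar measure. Therefore $\ell_{2d}\circ q'\sim c\,L_0C(\xi^0)^{-1}\Lambda$ on these $f$.

For such $f$ both $\Lambda(f)$ and $Z^\circ(f)$ are polynomial in unramified twists, so \eqref{tag:42} holds whenever $C(\xi)$ is finite. In $C(\xi')$ the two pairs inside each triple contribute $(1-p^{-1})^{-2}$. Every other factor involving some $\chi_k$ is finite and non-zero by general position, and depends on one family only. Thus $C(\xi')\sim C(\xi^0)$, and
\begin{equation}\label{tag:73}
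\ell_{2d}\circ q'\sim c\,L_0\,Z^\circ
\end{equation}
on sections supported in $\bar B\varsigma H$. Characters in different blocks are unlinked, so $I(\xi')$ is a product of two standard modules. Its space of $H$-invariant functionals has dimension one \cite{Chan}. Hence \eqref{tag:73} holds on all of $I(\xi')$.

\smallskip\noindent\emph{Step 4: reordering.}
Let $\xi$ be the sequence with the same blocks arranged by decreasing weight, as in \S\ref{ssec:43}. Let $q:I(\xi)\to\scra_{2d,p}$ be the corresponding surjection. Then $I(\xi)\simeq I(\xi')$. This isomorphism respects the Whittaker functionals and the irreducible quotients up to one scalar for each factor of $G$. So \eqref{tag:73} holds for $q$.

Let $f\in I(\xi)$ be supported on $\bar B\varsigma H(\ZZ_p)$ and equal to $1$ on $\varsigma H(\ZZ_p)$. Then $\Lambda(f)$ is constant, and $q(f)$ is a constant multiple of $\phi$ by the analogue of \eqref{tag:72}. We conclude that
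\[\ell_{2d}(\phi)\sim c\,L_0Z^\circ(f)\sim c\,L_0C(\xi)^{-1}\sim c\prod_{\lambda_i>\mu_j}\gamma\bigl(\half,\alpha_i\beta_j^{-1}\bigr)^{-1}.\qed\]

\appendix
\section{Archimedean computations}\label{sec:a}

Define $\scri_\infty(w)=\int_{H_k(\RR)}\langle hw,Jw\rangle\,\d h$ on every $\scra_{k,\infty}$. On a Weil representation $J$ is the antiunitary operator induced by conjugation of coordinates, which reverses the symplectic form. It satisfies $J\omega(h,g)=\omega(\bar h,\bar g)J$. Indeed, the two sides can differ only by a character, and they agree on the diagonal torus, because $J$ preserves the lines spanned by the monomials of the Fock model.

\subsection{Invariance along the chain}

\begin{lemma}\label{lem:a1}
If $w\in\scra_{k,\infty}$ and $w'\in\scra_{k+1,\infty}$ are linked, then $\scri_\infty(w)\sim\scri_\infty(w')$.
\end{lemma}

\begin{proof}
In the notation of \S\ref{ssec:24} let $b\in\scrb_\infty$ map to both vectors, and consider
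\begin{equation}\label{tag:a1}
\int_{\U(W)}\int_{\U(V')}\langle(h,g)b,Jb\rangle\,\d h\,\d g.
\end{equation}
We first show that this converges absolutely. Put $e=\dim W-\dim V'\in\{2,-1\}$ and use the Cartan decompositions. A coefficient of the Weil representation is bounded by a multiple of $\prod x^{-1/2}$, where $x$ runs over the singular values greater than $1$ on the real symplectic space. A coefficient of a discrete series times the Jacobian is bounded by $\delta^{1/2}$ times any negative power of the logarithmic norm, where $\delta$ is the modulus character.

The logarithm of the resulting bound is linear on cones spanned by the rays on which $r$ coordinates for $\U(W)$ and $s$ coordinates for $\U(V')$ equal $x>1$, the others being $1$. On such a ray the exponent of $x$ is
\begin{multline*}
r(\dim W-r)+s(\dim V'-s)-(r\dim V+s\dim W-2rs)\\
=-r+(r-s)(e-r+s).
\end{multline*}
The last product is positive only if $e=2$ and $r-s=1$, when it equals $1\leq r$. So the exponent is never positive, which proves convergence.

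The same estimate shows that $\omega_{V,W}|_{\U(W)}$ and $\omega_{V',W}|_{\U(V')}$ are tempered. By (T4) and \cite[\S6]{Howe}, the relevant isotypic closed subspaces are $\pi\boxtimes\pi^{\circ\vee}$ and $\sigma\boxtimes\sigma^{\circ\vee}$. By Schur orthogonality, integrating a coefficient over $\U(W)$ gives a non-zero multiple of the inner product of the images under $\omega_{V,W}\otimes\pi^\circ\to\pi$. Likewise, integrating over $\U(V')$ gives a non-zero multiple of the inner product of the images under $\omega_{V',W}\otimes\sigma^\vee\to\sigma^{\circ\vee}$. By uniqueness each theta map commutes with $J$ up to a scalar. Each of these constants involves only one family. So the two iterated integrals in \eqref{tag:a1} are $\scri_\infty(w)$ and $\scri_\infty(w')$ up to $\sim$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:44}}

By Lemma \ref{lem:a1} it suffices to compute $\scri_\infty(\bfP)$. After conjugation by a real diagonal element of $H$, which fixes $\bfP$, the real group is $K=\U(N+1)\times\U(N)$. The operator $J$ conjugates the coefficients of polynomials, and $\bfP$ has rational coefficients. Hence $\scri_\infty(\bfP)\sim\int_K|\bfP(k)|^2\,\d k$.

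Apply \eqref{tag:42} over $\CC$ to the characters $\xi_m=|\cdot|_\CC^{-a_m}$ and to the spherical vector $f^\circ$. The condition on exponents holds because the $a_m$ decrease. Since $r_m=a_m+\rho_m$, the function $f^\circ|\bfP|^2$ transforms under $\bar B$ by $\prod_m|e_m|_\CC^{2\rho_m}$. It is therefore a density on $\bar B\backslash G$. Integrating it over $K$ and over the open orbit, we get
\[\int_K|\bfP(k)|^2\,\d k\sim\Lambda(f^\circ)=Z^\circ(f^\circ)\prod_{m\text{ odd}}\ \prod_{m'\text{ even}}\Gamma_\CC\bigl(\half+|a_m-a_{m'}|\bigr).\]
By Stade's formula (see \cite{IM} for the complex case), the Rankin-Selberg integral of two normalized spherical Whittaker functions is the $L$-factor. Thus $Z^\circ(f^\circ)$ is the product of the normalizing constants of the two Jacquet integrals. These are non-zero because the left side is positive, and each depends on one family only. The same is true of every Gamma factor involving an inserted weight. What remains is $\prod_{i,j}\Gamma_\CC(\frac12+|\lambda_i-\mu_j|)$. \qed

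\end{document}
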